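# The optimal torsion bound for zero-cycles on Severi–Brauer flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Severi–Brauer flag variety of type $(n_1,\dots,n_k)$ for an algebra of index $n$, and let $d=\gcd(n_1,\dots,n_k,n)$. We prove that, over any field, the Chow group $A_0(X)$ of zero-cycles of degree zero is killed by the product of the primes $p$ with $p^2\mid d$ and $p\mid n/d$. This bound is attained for every pair $(d,n)$. In particular $A_0(X)$ can be nonzero, which answers a question of C-Ramachandran and Hogadi. We also compute $A_0(X)$ for all generic tensor products of symbol algebras of $p$-power degree.

## 1. Introduction

Let $A$ be a central simple algebra of index $n$ over a field $F$. Let $X=\mathrm{SB}_{n_1,\dots,n_k}(A)$ be the variety of flags of right ideals of reduced dimensions $n_1<\dots<n_k$. Put
$$d=\gcd(n_1,\dots,n_k,n),\qquad A_0(X)=\ker\big(\deg:\mathrm{CH}_0(X)\to\mathbb Z\big).$$

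### Previous results

Panin [Pa] proved that $A_0$ vanishes for Severi–Brauer varieties. Krashen [Kr1] proved vanishing for $d=1$, and for $d=2$ when $\exp A\mid 2$ or $n\mid 4$. Both results have mild restrictions on the field. Chernousov and Merkurjev [CM] proved vanishing over all fields for $d=1$, and for $d=2$ when $4\nmid\exp A$. Krashen [Kr2] gave torsion bounds in exponent 2.

The best general bound is due to C-Ramachandran and Hogadi [CH, Theorem 1.3]:
$$\gcd(d,n/d)\cdot A_0(X)=0 .$$
They also obtain vanishing when $d=2$, $8\nmid n$ and $\operatorname{char}F\nmid n$, the bound $2$ when $d=4$ and $4\nmid\exp A$, and vanishing over local and global fields. They ask whether $A_0(X)$ is always zero [CH, Question 1.1]. Nonzero groups $A_0$ were known for other projective homogeneous varieties; see [CM] and Vishik's example in [Kr1].

### New results

For $d\mid n$ define the squarefree integer
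$$e(d,n)=\prod_{p\ \text{prime},\ \ p^2\mid d,\ \ p\mid n/d}p .$$

**Theorem A.** *Over any field, $e(d,n)\cdot A_0(X)=0$. In particular, $A_0(X)=0$ if $d$ is squarefree or $n$ is cubefree.*

For example, if $d=p^b$ and $n=p^{2b}$, the previous bound is $p^b$. The new bound is $p$ for $b\ge2$, and $1$ for $b=1$.

Write $(s,t)_q$ for the symbol algebra with generators $x,y$ and relations $x^q=s$, $y^q=t$, $xy=\zeta yx$, where $\zeta$ is any primitive $q$-th root of unity. A tensor product of symbol algebras in independent variables is a division algebra, being a central localization of a skew polynomial domain.

**Theorem B.** *Let $d\mid n$ and $e=e(d,n)$. Over $\mathbb C(s_1,t_1,s_2,t_2)$, the division algebra $D=(s_1,t_1)_{n/e}\otimes(s_2,t_2)_e$ of degree $n$ satisfies*
$$A_0(\mathrm{SB}_d(D))\cong\mathbb Z/e .$$

So Theorem A is optimal for every pair $(d,n)$, and the question of [CH] has a negative answer. The smallest counterexample has $n=8$ and $d=4$.

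Theorem B comes from the following computation. For partitions, $\nu\subseteq\lambda$ means $\nu_i\le\lambda_i$ for all $i$.

**Theorem C.** *Let $p$ be a prime, $\lambda=(\lambda_1\ge\dots\ge\lambda_r)$ a partition of $a$, and $0\le b\le a$. Let*
$$D_\lambda=\bigotimes_{i=1}^r(s_i,t_i)_{p^{\lambda_i}}\quad\text{over}\quad\mathbb C(s_1,t_1,\dots,s_r,t_r).$$
*Then $A_0(\mathrm{SB}_{p^b}(D_\lambda))\cong(\mathbb Z/p)^{N-1}$, where $N$ is the number of partitions $\nu\subseteq\lambda$ of $b$.*

For $\lambda=(r,r-1,\dots,1)$ and $b=a-1$ we get $N=r$. Thus the rank of $A_0$ is unbounded, even when $n/d=p$.

The upper bounds come from two explicit Chern classes, which we compare with norms from extensions that lower the index. The lower bounds come from actions of finite abelian groups on curves in a Grassmannian.

Several tools are borrowed. The reduction to $p$-special fields follows [Kr1, CM], and lifting to characteristic zero is used as in [CH]. The description of $D_\lambda$ by a finite symplectic module goes back to Tignol and Amitsur [TA]. Fixed points of finite abelian groups were used to study splitting fields by Reichstein and Youssin [RY].

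## 2. Preliminaries and reductions

We use three known facts.

* **(F1)** $X$ has a point over a field $E$ if and only if $\operatorname{ind}A_E\mid d$. In that case $X_E$ is rational [Bl, MPW].
* **(F2)** If each of two smooth projective varieties is rational over the function field of the other, then their groups $A_0$ are isomorphic ([Fu, Example 16.1.11], [Kr2, §3]).
* **(F3)** $A_0(\mathrm{SB}_1(A))=0$ [Pa, CM].

By (F1) and (F2), $A_0(X)\cong A_0(\mathrm{SB}_d(D))$, where $D$ is the division algebra Brauer equivalent to $A$. Also $A_0(X_E)=0$ whenever $X(E)\neq\emptyset$. For a finite extension $L/F$, write $N_{L/F}$ for push-forward along $X_L\to X$. Since $N_{L/F}(z_L)=[L:F]z$, the group $A_0(X)$ is killed by $n$.

Let $E/F$ be finite with $X(E)\ne\emptyset$. Write $[E]\in\mathrm{CH}_0(X)$ for the push-forward of the fundamental class along an $F$-morphism $\operatorname{Spec}E\to X$. It does not depend on the morphism, because $A_0(X_E)=0$. A closed point $x$ has class $[F(x)]$, and
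$$[E']=[E':E]\cdot[E]\qquad\text{for } E\subseteq E'. \tag{1}$$
We extend this notation additively to finite products of fields.

A field is *$p$-special* if all its finite extensions have $p$-power degree. Let $F$ be $p$-special of characteristic zero. Then $\mu_p\subset F$, and every finite extension of $F$ is $p$-special and is a tower of cyclic extensions of degree $p$. At each step of such a tower, the index of an algebra stays the same or is divided by $p$. In particular, every zero-cycle on $X$ has degree divisible by $n/d$.

Sections 3 and 4 prove the following two statements.

**Proposition 2.1.** *Let $F$ be $p$-special of characteristic zero, $D$ a central division $F$-algebra of degree $n$, and $d\mid n$. Then $p\cdot A_0(\mathrm{SB}_d(D))=0$.*

**Proposition 2.2.** *In the same situation, if $d=p$, then $A_0(\mathrm{SB}_d(D))=0$.*

*Proof of Theorem A from these propositions.* We may assume that $X=\mathrm{SB}_d(D)$ with $D$ a division algebra.

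First let $\operatorname{char}F=0$. Fix a prime $p$, and put $a=v_p(n)$ and $b=v_p(d)$. Let $F'$ be the fixed field of a Sylow pro-$p$ subgroup of the absolute Galois group. Then $F'$ is $p$-special and $\operatorname{ind}D_{F'}=p^a$. Since $F'$ is a union of extensions of degree prime to $p$, the $p$-primary part of $A_0(X)$ injects into $A_0(X_{F'})$.

The latter group is killed by $p$, by Proposition 2.1. It is zero if $b=0$ by (F3), if $b=1$ by Proposition 2.2, and if $b=a$ because then $X(F')\ne\emptyset$. This proves the theorem in characteristic zero.

Now let $\operatorname{char}F>0$. Choose a complete discrete valuation ring $R$ with residue field $F$ and fraction field $K$ of characteristic zero. Lift $D$ to an Azumaya $R$-algebra $\mathcal D$. Then $\mathcal D_K$ is a division algebra of degree $n$, since a pair of zero divisors could be scaled to reduce to such a pair in $D$.

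The specialization map $\mathrm{CH}_0(\mathrm{SB}_d(\mathcal D_K))\to\mathrm{CH}_0(X)$ of [Fu, §20.3] preserves degrees. It is also surjective. Indeed, given a closed point $x\in X$, successively lifting minimal polynomials gives a finite free local $R$-algebra $R'$ with $R'\otimes_RF=F(x)$. By smoothness and Hensel's lemma, $x$ lifts to an $R'$-point, whose generic fibre specializes to $[x]$. Hence $A_0(X)$ is a quotient of $A_0(\mathrm{SB}_d(\mathcal D_K))$. ∎

## 3. The exponent is squarefree

We prove Proposition 2.1 by induction on $n$, for fixed $d$ and all $p$-special fields of characteristic zero. If $n=d$, then $X=\mathrm{SB}_d(D)$ is a point. Assume $n>d$, and put
$$\varepsilon=c_{\dim X}(T_X)\in\mathrm{CH}_0(X).$$
Its degree is the Euler characteristic $\binom nd$ of the Grassmannian. As $n$ is a power of $p$,
$$\deg\varepsilon=c\cdot\frac nd,\qquad c=\binom{n-1}{d-1}\not\equiv0\pmod p .$$

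**Lemma 3.1.** *If $L/F$ is finite and $\operatorname{ind}D_L=n/p$, then $\varepsilon_L\in p\,\mathrm{CH}_0(X_L)$.*

*Proof.* Write $D_L=M_p(C)$ with $C$ a division algebra. Let $\xi_0$ generate a maximal subfield of $C$, and let $\Omega\subset\bar L$ be the set of its $n/p$ conjugates. Choose $\alpha_1,\dots,\alpha_p\in L$ so that the sets $\Omega+\alpha_i$ are disjoint. Then
$$\xi=\operatorname{diag}(\xi_0+\alpha_1,\dots,\xi_0+\alpha_p)\in D_L$$
has $n$ distinct eigenvalues.

As an element of the Lie algebra of $\mathrm{GL}_1(D_L)$, $\xi$ defines a vector field on $X_L$. Over $\bar L$, where $X$ is a Grassmannian, its zeros are the sums of $d$ eigenlines of $\xi$. These zeros are nondegenerate, because the eigenvalues of the linearization are differences of distinct eigenvalues of $\xi$. So $\varepsilon_L$ is the class of the zero scheme, which is the étale $L$-scheme corresponding to the Galois set
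$$\Big\{(J_1,\dots,J_p):\ J_i\subseteq\Omega,\ \ \textstyle\sum_i|J_i|=d\Big\}.$$

The tuples with exactly one nonempty $J_i$ form $p$ isomorphic Galois sets. The class of a closed point depends only on its residue field, so these tuples contribute an element of $p\,\mathrm{CH}_0(X_L)$.

Consider any other closed point of the zero scheme, with residue field $E$. Some $J_i$ with $0<|J_i|<d$ is stable under $\operatorname{Gal}(\bar L/E)$. The corresponding sum of eigenlines of $\xi_0$ is an $E$-point of $\mathrm{SB}_{|J_i|}(C)$. Hence $\operatorname{ind}D_E<d\le\operatorname{ind}D_L$. A tower of degree $p$ extensions from $L$ to $E$ therefore contains a field $E'\ne E$ with $\operatorname{ind}D_{E'}=d$. By (1), $[E]=[E:E']\cdot[E']$ lies in $p\,\mathrm{CH}_0(X_L)$. ∎

Let $x\in X$ be a closed point. Its residue field contains a field $L\supset F$ with $\operatorname{ind}D_L=n/p$. So $[x]=N_{L/F}(y)$ for some $y\in\mathrm{CH}_0(X_L)$, and $\deg y=jn/(pd)$ for an integer $j$.

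By Lemma 3.1, $\varepsilon_L=pz$ with $\deg z=cn/(pd)$. Then $cy-jz$ lies in $A_0(X_L)$, which is killed by $p$ by induction. Thus $pc\,y=j\varepsilon_L$. Taking norms gives
$$pc\,[x]=j[L:F]\,\varepsilon .$$
So $pc\cdot\mathrm{CH}_0(X)\subseteq\mathbb Z\varepsilon$. As $\deg\varepsilon\neq0$, it follows that $pc\cdot A_0(X)=0$. The group $A_0(X)$ is $p$-primary and $p\nmid c$, so Proposition 2.1 follows. ∎

## 4. Vanishing for $d=p$

We prove Proposition 2.2. Let $F$ be $p$-special of characteristic zero, $D$ a division algebra of degree $n=p^a$, and $X=\mathrm{SB}_p(D)$. If $a=1$, then $X$ is a point, so assume $a\ge2$.

### 4.1. A distinguished zero-cycle

Let $\mathcal I\subset D\otimes\mathcal O_X$ be the tautological right ideal, and let $\mathcal B$ be its sheaf of endomorphisms as a right $D\otimes\mathcal O_X$-module. Over $\bar F$ we have $D=\operatorname{End}V$, $X=\operatorname{Gr}(p,V)$ and $\mathcal B=\mathcal End(S)$, where $S$ is the tautological subbundle. Put
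$$\ell=\frac{n-p}{p-1},\qquad \eta=c_{p(p-1)}(\mathcal B)^{\ell}.$$
Since $\ell p(p-1)=p(n-p)=\dim X$, the class $\eta$ lies in $\mathrm{CH}_0(X)$.

**Lemma 4.1.** *We have $\deg\eta=c\cdot n/p$ for an integer $c$ prime to $p$.*

*Proof.* Work over $\bar F$, and let $x_1,\dots,x_p$ be the Chern roots of $S^\vee$. Then $c_{p(p-1)}(\mathcal B)$ equals $\Delta=\prod_{i\ne j}(x_i-x_j)$. For a symmetric polynomial $P$ of degree $p(n-p)$,
$$\int_{\operatorname{Gr}(p,n)}P=\frac1{p!}\cdot\Big(\text{coefficient of }(x_1\cdots x_p)^{n-1}\text{ in }P\Delta\Big).$$
This standard formula is checked on Schur polynomials using the bialternant formula: both sides are $1$ for the rectangular partition $(n-p,\dots,n-p)$ and $0$ for the others.

Put $k=\ell+1=1+p+\dots+p^{a-1}$, so that $k(p-1)=n-1$. Then $p!\deg\eta$ is the constant term of $\prod_{i\neq j}(1-x_j/x_i)^k$. By Dyson's identity [Go], this constant term is $(pk)!/(k!)^p$.

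Legendre's formula gives $v_p((pk)!)=k+v_p(k!)$ and $(p-1)v_p(k!)=k-a$. Hence $v_p(\deg\eta)=a-1$. ∎

The main step is the following.

**Proposition 4.2.** *For every subfield $L\subset D$ of degree $p$ over $F$, we have $\eta\in N_{L/F}\mathrm{CH}_0(X_L)$.*

Fix such an $L$, and write $L=F(u)$ with $u^p=\alpha\in F^\times$. The group $D^\times$ acts on $X$ and $\mathcal I$ by left multiplication, and $F^\times$ acts trivially on $X$ and $\mathcal B$. So the class of $u$ generates a group $G\cong\mathbb Z/p$ acting on $X$, and $\mathcal B$ is a $G$-equivariant bundle.

### 4.2. Two sources of norms

**Lemma 4.3.** *Let $U\subset X$ be the complement of the fixed locus of $G$. Let $O\subset U$ be the preimage of a closed point of $U/G$. Then $[O]\in N_{L/F}\mathrm{CH}_0(X_L)$.*

*Proof.* Let $K$ be the residue field of that closed point. Then $O=\operatorname{Spec}M$ for a $G$-Galois $K$-algebra $M$. The equivariant inclusion $O\to X$ is given by a right ideal $I\subset D\otimes_FM$ of reduced dimension $p$ with $\sigma(I)=uI$. Here $\sigma$ is a generator of $G$, acting on the factor $M$.

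The map $\phi=u^{-1}\sigma:I\to I$ is $\sigma$-semilinear, commutes with the right action of $D_K$, and satisfies $\phi^p=\alpha^{-1}$. Therefore $I$ is a $(Q,D_K)$-bimodule, where
$$Q=\bigoplus_{i=0}^{p-1}M\phi^i$$
is a cyclic central simple $K$-algebra of degree $p$.

We have $\dim_KI=np^2\le n^2$. So, as a right $D_K$-module, $I$ embeds in $D_K$. Fix an embedding. For a right ideal $J$ of $Q$ of reduced dimension $1$, the submodule $JI\cong J\otimes_QI$ is then a right ideal of $D_K$ of reduced dimension $p$. This construction works over any commutative $K$-algebra and defines a morphism $\mathrm{SB}_1(Q)\to X_K$.

Both $M$ and $K[\phi]\cong K\otimes_FL$ are maximal étale subalgebras of $Q$, so both split $Q$. They define zero-cycles of degree $p$ on $\mathrm{SB}_1(Q)$, which are rationally equivalent by (F3). Pushing forward to $X$ gives $[O]=[M]=[K\otimes_FL]$, which is a norm from $L$. ∎

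**Lemma 4.4.** *Let $Z$ be a smooth projective geometrically integral $F$-variety, $\pi:Z_L\to Z$ the projection, and $\mathcal L$ a line bundle on $Z_L$. Then $c_i(\pi_*\mathcal L)\in\pi_*\mathrm{CH}^i(Z_L)$ for $0<i<p$.*

*Proof.* Write $\mathcal L=\mathcal L_1\otimes\mathcal L_2^{-1}$ with $\mathcal L_1,\mathcal L_2$ globally generated. The bundle $\pi_*\mathcal O_{Z_L}$ is trivial, so each $\pi_*\mathcal L_j$ is globally generated of rank $p$. Since $F$ is infinite, $\pi_*\mathcal L_j$ has a section $f_j$ that vanishes at no point of codimension less than $p$.

Regard $f_j$ also as a section of $\mathcal L_j$. Let $W\subset Z$ be the image of the union of the two zero loci in $Z_L$. The bundle $\pi_*\mathcal L$ is trivial over $Z\setminus W$, so $c_i(\pi_*\mathcal L)$ is represented by a cycle supported on $W$.

Let $z\in W$ have codimension $i<p$ in $Z$. Suppose $F(z)\otimes L$ is a field. Then $z$ has a single preimage $z'$, and the fibre of $\pi_*\mathcal L_j$ at $z$ is the fibre of $\mathcal L_j$ at $z'$. So one of the $f_j$ vanishes at $z$ as a section of $\pi_*\mathcal L_j$, a contradiction.

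Hence $F(z)\otimes L\cong F(z)^p$. The cycle $\overline{\{z\}}$ is then the push-forward of the closure of any preimage of $z$. ∎

### 4.3. Proof of Proposition 4.2

We use equivariant Chow groups [EG]. For a smooth quasi-projective $G$-scheme $W$, put
$$R_G(W)=\mathrm{CH}^*_G(W)/N_{L/F}\mathrm{CH}_G^*(W_L),\qquad R(W)=\mathrm{CH}^*(W)/N_{L/F}\mathrm{CH}^*(W_L).$$
By the projection formula, these are graded $\mathbb F_p$-algebras. Pull-back, proper push-forward and forgetting the action all descend to them.

Let $\chi$ be a nontrivial character of $G$, and put $\zeta=\chi(u)$ and $\theta=c_1^G(\chi)$. If $G$ acts trivially on $W$, then $\mathrm{CH}^*_G(W)=\mathrm{CH}^*(W)[\theta]/(p\theta)$. This holds because $(\mathbb A^{j+1}\setminus0)/\mu_p$ is the complement of the zero section in $\mathcal O_{\mathbb P^j}(-p)$. So in this case $R_G(W)$ is the polynomial ring $R(W)[\theta]$.

**Step 1: the fixed locus.** Over $\bar F$, write $V=\bigoplus_{i\in\mathbb Z/p}V_i$, where $u$ acts on $V_i$ by $\zeta^i\sqrt[p]\alpha$. Each $V_i$ has dimension $n/p$. The geometric components of $X^G$ are the products $\prod_i\operatorname{Gr}(d_i,V_i)$ with $\sum d_i=p$.

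The absolute Galois group permutes these components through $\operatorname{Gal}(L/F)$, by cyclic shifts of $(d_i)$. The only invariant tuple is $(1,\dots,1)$. Hence $X^G=Z\sqcup Z'$, where $Z$ is a form of $\prod_i\mathbb P(V_i)$ and $Z'$ admits a morphism to $\operatorname{Spec}L$. We have
$$\dim Z=n-p=(p-1)\ell .$$
The projection $Z'_L\to Z'$ has a section, so $R_G(Z')=0$.

**Step 2: an equivariant lift of $\eta$ that vanishes on $Z$.** Decompose $\mathcal B|_Z=\bigoplus_{k\in\mathbb Z/p}\mathcal B_k\otimes\chi^k$ into eigenbundles. Left multiplication by $L$ preserves $\mathcal I|_Z$, so each $\mathcal B_k$ is an $L\otimes\mathcal O_Z$-module.

Over $\bar F$ we have $S|_Z=\bigoplus S_i$ with line bundles $S_i\subset V_i$, and $\mathcal B_k=\bigoplus_i\mathcal Hom(S_i,S_{i+k})$. So $\mathcal B_k$ is an invertible $L\otimes\mathcal O_Z$-module. By Lemma 4.4, $c_i(\mathcal B_k)=0$ in $R(Z)$ for $0<i<p$.

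Let $\mathfrak a\subset R(Z)[\theta]$ be the ideal generated by the homogeneous elements of $R(Z)$ of degree at least $p$. Modulo $\mathfrak a$, the total equivariant Chern class is
$$c^G(\mathcal B|_Z)\equiv\prod_{k\in\mathbb Z/p}(1+k\theta)^p=1-\theta^{p(p-1)} .$$
Moreover $\mathfrak a^\ell=0$, because $p\ell>\dim Z$. Therefore the class
$$\tilde\eta=\big(c^G_{p(p-1)}(\mathcal B)+\theta^{p(p-1)}\big)^\ell\in \mathrm{CH}_G^{\dim X}(X)$$
restricts to zero in $R_G(Z)$. Forgetting the action sends $\theta$ to $0$ and $\tilde\eta$ to $\eta$.

**Step 3: localization.** The group $G$ acts freely on $U=X\setminus X^G$, so $\mathrm{CH}_G^{\dim X}(U)=\mathrm{CH}_0(U/G)$. Let $\iota:Z\to X$ be the inclusion. The localization sequence and $R_G(Z')=0$ give
$$\tilde\eta=\iota_*\gamma+\sum_j m_j[O_j]\quad\text{in }R_G(X),$$
with $\gamma\in R_G(Z)$, $m_j\in\mathbb Z$, and $O_j$ as in Lemma 4.3.

Restrict this equality to $Z$. The $O_j$ are disjoint from $Z$, so Step 2 and the self-intersection formula give
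$$0=c^G_{\rm top}(\mathcal N)\,\gamma\quad\text{in }R(Z)[\theta],$$
where $\mathcal N$ is the normal bundle of $Z$. Only nontrivial characters of $G$ occur in $\mathcal N$. So $c^G_{\rm top}(\mathcal N)$ is a polynomial in $\theta$ with leading coefficient in $\mathbb F_p^\times$, and it is not a zero divisor. Hence $\gamma=0$.

Forgetting the action gives $\eta=\sum m_j[O_j]$ in $R(X)$. This is zero by Lemma 4.3. ∎

### 4.4. Proof of Proposition 2.2

We use induction on $a$. Let $x\in X$ be a closed point. In a tower of degree $p$ extensions from $F$ to $F(x)$, let $F'\subset L$ be the first step at which the index of $D$ drops. Then $D_{F'}$ is a division algebra and $\operatorname{ind}D_L=n/[L:F']$, so $L$ embeds in $D_{F'}$.

Proposition 4.2 over $F'$ gives $\eta_{F'}=N_{L/F'}(z)$ with $z\in\mathrm{CH}_0(X_L)$. By Lemma 4.1, $\deg z=cn/p^2$.

Write $[x]=N_{L/F}(y)$. Then $\deg y=jn/p^2$ for an integer $j$. By induction $A_0(X_L)=0$, so $cy=jz$. Taking norms gives
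$$c\,[x]=j[F':F]\,\eta .$$
Thus $c\cdot\mathrm{CH}_0(X)\subseteq\mathbb Z\eta$, and so $c\cdot A_0(X)=0$. As $A_0(X)$ is $p$-primary and $p\nmid c$, we get $A_0(X)=0$. ∎

This completes the proof of Theorem A.

## 5. Generic products of symbol algebras

We prove Theorem C. Put
$$D=D_\lambda,\quad q_i=p^{\lambda_i},\quad n=p^a,\quad d=p^b,\quad m=n/d,\quad X=\mathrm{SB}_d(D),$$
and let $F$ be the centre of $D$.

### 5.1. Symplectic modules

A *symplectic module* is a finite abelian $p$-group $M$ with a nondegenerate alternating pairing $\omega:M\times M\to\mathbb C^\times$. We recall some elementary facts about them.

For a power $q>1$ of $p$, a *$q$-pair* is a pair $(u,v)$ of elements killed by $q$ such that $\omega(u,v)$ has order $q$. It spans an orthogonal direct summand isomorphic to $(\mathbb Z/q)^2$. Every $M$ is an orthogonal sum of such summands. So $M\cong\bigoplus_i(\mathbb Z/p^{\mu_i})^2$ for a unique partition $\mu$, the *type* of $M$.

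A *frame* of $M$ is a sequence of $p^{\mu_i}$-pairs $(u_i,v_i)$ giving such an orthogonal decomposition. Any $p^{\mu_i}$-pair is the $i$-th pair of some frame.

If $I\subset M$ is isotropic, then $I^\perp/I$ is a symplectic module. We call its type $\nu$ the *cotype* of $I$. Since $I^\perp/I$ is a subquotient of $M$, we have $\nu\subseteq\mu$. Conversely, given a frame and a partition $\nu\subseteq\mu$, the subgroup
$$\textstyle\sum_i\langle p^{\nu_i}u_i\rangle \tag{2}$$
is isotropic of cotype $\nu$.

### 5.2. A presentation of $\mathrm{CH}_0(X)$

Let $V=\bigotimes_i\mathbb C^{q_i}$. Let $A_i,B_i$ act on the $i$-th factor by $A_ie_j=\zeta_i^je_j$ and $B_ie_j=e_{j+1}$, for $j\in\mathbb Z/q_i$. Here $\zeta_i$ is the root of unity defining the $i$-th symbol algebra.

These operators generate a subgroup $\Gamma\cong\bigoplus(\mathbb Z/q_i)^2$ of $\mathrm{PGL}(V)$. Choose lifts $\hat g\in\mathrm{GL}(V)$ of the elements $g\in\Gamma$. They form a basis of $\operatorname{End}V$. The rule $\hat g\hat h=\omega(g,h)\hat h\hat g$ makes $\Gamma$ a symplectic module of type $\lambda$.

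Let $T=\mathbb G_m^{2r}$, with coordinates $\sigma_i,\tau_i$, and put $s_i=\sigma_i^{q_i}$ and $t_i=\tau_i^{q_i}$. Identify $\Gamma$ with $\prod\mu_{q_i}^2\subset T$ in such a way that $A_i\otimes\sigma_i$ and $B_i\otimes\tau_i$ are $\Gamma$-invariant. Here $\Gamma$ acts on $\operatorname{End}V$ by conjugation and on $T$ by translation. Then
$$F=\mathbb C(T)^\Gamma,\qquad D=(\operatorname{End}V\otimes\mathbb C(T))^\Gamma=\bigoplus_{g\in\Gamma}Fz_g ,$$
where $z_g=\hat g\otimes\chi_g$ for a suitable monomial $\chi_g$.

Let $Y=\operatorname{Gr}(d,V)$, and write $S_y\subset V$ for the subspace given by $y\in Y(\mathbb C)$. By Galois descent, $X$ is the generic fibre of
$$\mathcal X=(Y\times T)/\Gamma\longrightarrow T/\Gamma .$$
An orbit $\Gamma y$, with stabilizer $\Gamma_y$, gives the subvariety $(\Gamma y\times T)/\Gamma$ of $\mathcal X$. Its generic point is a closed point of $X$ with residue field $\mathbb C(T)^{\Gamma_y}$. This defines a degree-preserving homomorphism
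$$\Phi:Z_0(Y)^\Gamma\to\mathrm{CH}_0(X)$$
on the group of $\Gamma$-invariant zero-cycles of $Y$.

**Lemma 5.1.** *The map $\Phi$ is surjective. Its kernel is generated by cycles of the form*
$$\sum_{g\in\Gamma/H}g_*\operatorname{div}(f), \tag{3}$$
*where $C\subset Y$ is an integral closed curve with stabilizer $H\subseteq\Gamma$, and $f\in\mathbb C(C)^\times$ is an $H$-eigenfunction.*

*Proof.* We first show that restriction $\mathrm{CH}_{2r}(\mathcal X)\to\mathrm{CH}_0(X)$ is an isomorphism. It is surjective, and its kernel is generated by the classes of subvarieties $W$ that do not dominate $T/\Gamma$.

Such a $W$ lies in the zero set of a nonzero Laurent polynomial $h$ on $T/\Gamma$. The torus $T$ acts on $\mathcal X$ through the second factor. Choose a cocharacter $\rho$ of $T$ for which the monomials of $h$ have distinct weights, and let $w$ be the least weight. Let $\mathcal W\subset\mathcal X\times\mathbb A^1$ be the closure of
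$$\{(x,t):t\ne0,\ \rho(t)x\in W\}.$$
The function $t^{-w}h(\rho(t)x)$ is regular on $\mathcal X\times\mathbb A^1$ and vanishes on $\mathcal W$. At $t=0$ it is a nonzero multiple of a monomial, hence a unit. So $\mathcal W$ has fibre $W$ at $t=1$ and empty fibre at $t=0$. Thus $[W]=0$.

Now apply [FMSS, Theorem 1]. For an action of a connected solvable group, it says that $\mathrm{CH}_k$ is generated by the stable $k$-dimensional subvarieties. It also says that the relations are generated by divisors of eigenfunctions on stable $(k+1)$-dimensional subvarieties.

Pull-back along the étale cover $Y\times T\to\mathcal X$ identifies the $T$-stable $2r$-cycles on $\mathcal X$ with $Z_0(Y)^\Gamma$. A $T$-stable subvariety of dimension $2r+1$ pulls back to $\bigcup_{g\in\Gamma/H}gC\times T$, with $C$ and $H$ as in the statement. A $T$-eigenfunction on it pulls back to a function $f\cdot\chi$ on $C\times T$, where $f\in\mathbb C(C)^\times$ and $\chi$ is a character of $T$. This product is $H$-invariant, so $f$ is an $H$-eigenfunction. Flat pull-back commutes with taking divisors, so the resulting relation is (3). ∎

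### 5.3. Generators

For an isotropic subgroup $I\subset\Gamma$, the subalgebra $E_I=\bigoplus_{g\in I}Fz_g$ is a subfield of $D$ of degree $|I|$. Evaluating the commuting operators $\hat g$, $g\in I$, on a common eigenvector gives
$$E_I\cong F(\chi_g:g\in I)=\mathbb C(T)^{I^\perp}.$$
Call $I$ *admissible* if it is isotropic of order $m$. Then $\operatorname{ind}D_{E_I}=d$, and we put $x_I=[E_I]\in\mathrm{CH}_0(X)$. This class has degree $m$. By §5.1, the cotypes of admissible subgroups are exactly the partitions $\nu\subseteq\lambda$ of $b$.

**Lemma 5.2.**

1. *For each $y\in Y(\mathbb C)$ there is an admissible $I$ with $\Gamma_y\subseteq I^\perp$. In particular $|\Gamma y|\ge m$.*
2. *If $|\Gamma y|=m$, then $\Gamma_y=I^\perp$, and $I$ is the kernel of $\Gamma_y\to\mathrm{PGL}(S_y)$.*
3. *For every admissible $I$ there is a point $y$ with $\Gamma_y=I^\perp$.*

*Proof.* For a subgroup $H\subseteq\Gamma$, put $R=H\cap H^\perp$. We use two standard facts. Every irreducible module over the twisted group algebra $\bigoplus_{h\in H}\mathbb C\hat h$ has dimension $|H/R|^{1/2}$. Every maximal isotropic subgroup of $H^\perp$ has order
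$$(|H^\perp|\,|R|)^{1/2}=n\,|H/R|^{-1/2}.$$

(1) Take $H=\Gamma_y$. Since $S_y$ is a module of dimension $d$, we have $|H/R|^{1/2}\le d$. So $H^\perp$ contains an isotropic subgroup $I$ of order $m$. Then $H\subseteq I^\perp$, and $I^\perp$ has index $m$.

(2) Comparing indices gives $H=I^\perp$. Then $R=I$ and $|H/R|=d^2$, so $S_y$ is irreducible. By Schur's lemma, $\hat h$ is scalar on $S_y$ exactly when $h\in R$.

(3) Take $H=I^\perp$, and let $S_y$ be an irreducible submodule of $V$. It has dimension $d$. Its stabilizer contains $I^\perp$, so equals $I^\perp$ by part (1). ∎

By Lemma 5.1, Lemma 5.2(1) and formula (1), **the classes $x_I$ generate $\mathrm{CH}_0(X)$.**

Call an orbit $\Gamma y$ *minimal* if it has $m$ elements. Define its cotype to be the cotype of $I=\Gamma_y^\perp$. Then $\Phi(\Gamma y)=x_I$.

### 5.4. Different cotypes are independent

**Lemma 5.3.** *For each partition $\nu$ there is a homomorphism $\varphi_\nu:\mathrm{CH}_0(X)\to\mathbb Z/p$ such that $\varphi_\nu(x_I)=1$ if $I$ has cotype $\nu$, and $\varphi_\nu(x_I)=0$ otherwise.*

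*Proof.* Define $\varphi_\nu$ on $Z_0(Y)^\Gamma$ by sending minimal orbits of cotype $\nu$ to $1$ and all other orbits to $0$. By Lemmas 5.1 and 5.2(3), it suffices to show that $\varphi_\nu$ kills each cycle (3).

Let $\tilde C\to C$, $c\mapsto\bar c$, be the normalization. Let $H_c\subseteq H$ be the stabilizer of $c\in\tilde C$. Since $f$ is an eigenfunction, $\operatorname{ord}_cf$ is constant on $H$-orbits. So the cycle (3) equals
$$\sum_{c\in\tilde C/H}\operatorname{ord}_c(f)\,[\Gamma_{\bar c}:H_c]\cdot\Gamma\bar c . \tag{4}$$

Each index $[\Gamma:H_c]$ is a power of $p$ and is at least $m$. Call $c$ *special* if $[\Gamma:H_c]=m$. Equivalently, $\Gamma\bar c$ is minimal and $H_c=\Gamma_{\bar c}$. Only special points contribute to the value of $\varphi_\nu$ on (4).

The degree of (4) is $\sum\operatorname{ord}_c(f)[\Gamma:H_c]$, and it is zero. Dividing by $m$ gives
$$\sum_{c\in\tilde C/H\ \text{special}}\operatorname{ord}_c(f)\equiv0\pmod p .$$
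It is therefore enough to show that *the orbits $\Gamma\bar c$ of all special points have the same cotype.*

Let $H_0\subseteq H$ be the subgroup acting trivially on $C$. For $h\in H_0$, the diagonalizable operator $\hat h$ preserves $S_y$ for all $y\in C$. Its characteristic polynomial on $S_y$ does not depend on $y$, since $C$ is complete and connected. Hence the subgroup
$$H_1=\{h\in H_0:\hat h\text{ is scalar on }S_y\}$$
does not depend on $y\in C$. Put $P=H_0/H_1$.

Let $c$ be special. Write $H_c=I^\perp$ with $I$ admissible, and put $M=I^\perp/I$. By Lemma 5.2(2), $H_0\cap I=H_1$, so $P$ embeds in $M$. The group $H_c/H_0$ acts faithfully on the smooth complex curve $\tilde C$ and fixes $c$, so it is cyclic. Hence $M/P$ is cyclic, and so is $p^jM/p^jP$ for every $j\geq 0$.

Writing $\operatorname{rk}$ for the minimal number of generators, we obtain
$$\operatorname{rk}(p^jP)\le\operatorname{rk}(p^jM)\le\operatorname{rk}(p^jP)+1 .$$
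But $\operatorname{rk}(p^jM)$ is even, because $M$ is symplectic. So $P$ determines all the numbers $\operatorname{rk}(p^jM)$, and these determine the type of $M$. Since $P$ does not depend on $c$, the proof is complete. ∎

### 5.5. Equal cotypes give equal classes

**Lemma 5.4.** *The class $x_I$ depends only on the cotype $\nu$ of $I$.*

*Proof.* Fix $\nu$. For each isotropic subgroup $K$ with $|K|\le m$, we show that all admissible $I\supseteq K$ of cotype $\nu$ have the same class. The case $K=0$ is the lemma. We use descending induction on $|K|$, and the case $|K|=m$ is trivial.

Let $|K|<m$, and suppose at least one such $I$ exists. Let $\mu$ be the type of $M=K^\perp/K$, so that $\nu\subsetneq\mu$. For a frame $\mathcal F$ of $M$, let $I(\mathcal F)$ be the preimage in $K^\perp$ of the subgroup (2). It is admissible of cotype $\nu$.

**Step 1: every such $I$ satisfies $x_I=x_{I(\mathcal F)}$ for some frame $\mathcal F$.** Choose $g\in I/K$ of order $p$. Let $j$ be least with $g\notin p^jM$, and write $g=p^{j-1}u$. Since $M[p^j]^\perp=p^jM$, there is $v\in M[p^j]$ with $\omega(g,v)\ne1$. Then $(u,v)$ is a $p^j$-pair.

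Complete it to a frame $\mathcal F$ in which it is the $i$-th pair, where $i$ is the last index with $\mu_i=j$. The type of $\langle g\rangle^\perp/\langle g\rangle$ is obtained from $\mu$ by lowering $\mu_i$ by one. The group $I^\perp/I$ is a subquotient of this module, so $\nu_i\le j-1$. Hence $g\in I(\mathcal F)/K$. Thus $I\cap I(\mathcal F)\supsetneq K$, and the induction hypothesis gives $x_I=x_{I(\mathcal F)}$.

Now fix an index $i$ with $\nu_i<\mu_i$, and put $q=p^{\mu_i}$. Since $p^{\nu_i}u_i\neq0$ in $M$, the induction hypothesis shows that $x_{I(\mathcal F)}$ depends only on the element $u_i$ of $\mathcal F$. Denote this class by $x(u_i)$.

**Step 2: $x(u)=x(v)$ for every $q$-pair $(u,v)$.** Choose a frame $\mathcal F$ with $i$-th pair $(u,v)$. Let $\mathcal F'$ be obtained from it by exchanging $u$ and $v$. Lift the elements of the frame to $K^\perp$, and put
$$K'=K+\sum_{j\ne i}\langle p^{\nu_j}u_j\rangle,\qquad E=E_{K'},\qquad k=p^{\mu_i-\nu_i}.$$
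Then $k[E:F]=m$.

The elements $z_u,z_v$ commute with $E$. Their powers $\alpha=z_u^q$ and $\beta=z_v^q$ lie in $E^\times$. They commute with each other up to the primitive $q$-th root of unity $\omega(u,v)$. So in $D\otimes_FF(t)$ we have
$$(z_u+tz_v)^q=\alpha+t^q\beta .$$

The element $w=(z_u+tz_v)^{q/k}$ therefore satisfies $w^k=\alpha+t^q\beta$. This equation is irreducible over $E(t)$ by Eisenstein's criterion. Let $B$ be the smooth projective $E$-curve with function field $E(t)(w)$. This field is a subfield of degree $m$ of the division algebra $D\otimes F(t)$, so $D$ has index $d$ over it. Hence there is an $F$-morphism $B\to X$.

The fibres of $t:B\to\mathbb P^1$ over $0$ and $\infty$ are the spectra of
$$E[W]/(W^k-\alpha)\cong E(z_u^{q/k})=E_{I(\mathcal F)},\qquad E[W]/(W^k-\beta)\cong E(z_v^{q/k})=E_{I(\mathcal F')}.$$
At infinity we use the coordinate $W=w/t^{q/k}$. The two fibres are rationally equivalent on $B$, so $x(u)=x(v)$.

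**Step 3: conclusion.** Let $u$ and $u'$ each be the first member of a $q$-pair. The elements $v\in M[q]$ with $\omega(u,v)^{q/p}=1$ form a proper subgroup of $M[q]$, and likewise for $u'$. A group is never the union of two proper subgroups. So there is $v$ such that both $(u,v)$ and $(u',v)$ are $q$-pairs. By Step 2, $x(u)=x(v)=x(u')$. Together with Step 1, this completes the induction. ∎

*Proof of Theorem C.* By §5.3 and Lemma 5.4, $\mathrm{CH}_0(X)$ is generated by $N$ classes $x_\nu$ of degree $m$, one for each partition $\nu\subseteq\lambda$ of $b$. Fix one such partition $\nu_0$. Then $A_0(X)$ is generated by the $N-1$ differences $x_\nu-x_{\nu_0}$. They are killed by $p$ by Theorem A, and they are linearly independent over $\mathbb F_p$ by Lemma 5.3. ∎

## 6. Proof of Theorem B

By Theorem A, it suffices to show that for each prime $p\mid e$, the $p$-primary part of $A_0(\mathrm{SB}_d(D))$ is $\mathbb Z/p$. Put $a=v_p(n)$ and $b=v_p(d)$, so that $2\le b\le a-1$.

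Write $D=D'\otimes D''$, where $D'$ is the $p$-primary component. For suitable primitive roots of unity,
$$D'=(s_1,t_1)_{p^{a-1}}\otimes(s_2,t_2)_p=D_{(a-1,1)} .$$
Put $X'=\mathrm{SB}_{p^b}(D')$ and $X''=\mathrm{SB}_{d/p^b}(D'')$. The partitions of $b$ contained in $(a-1,1)$ are $(b)$ and $(b-1,1)$. So $A_0(X')\cong\mathbb Z/p$ by Theorem C.

The varieties $\mathrm{SB}_d(D)$ and $X'\times X''$ have points over the same fields, and they are rational over those fields. By (F2), $A_0(\mathrm{SB}_d(D))\cong A_0(X'\times X'')$. It remains to show that push-forward $A_0(X'\times X'')\to A_0(X')$ is bijective on $p$-primary parts.

Let $E$ be a splitting field of $D''$ of degree prime to $p$. For $z\in A_0(X')$, the class $z\times[E]$ pushes forward to $\deg[E]\cdot z$. This gives surjectivity.

Restriction to $E$ is injective on $p$-primary parts. Over $E$ the push-forward is an isomorphism, since $X''_E$ is a Grassmannian. This gives injectivity. ∎

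**Remark.** The smallest example is $X=\mathrm{SB}_4(D)$ with $D=(s_1,t_1)_4\otimes(s_2,t_2)_2$ over $F=\mathbb C(s_1,t_1,s_2,t_2)$. The nonzero element of $A_0(X)$ is
$$[F(\sqrt{s_1})]-[F(\sqrt{s_2})].$$
This example was suggested by the invariant in $H^4(-,\mathbb Z/2)$ that Rost, Serre and Tignol [RST] attach to algebras of degree 4. That invariant also gives an independent check.

Apply it to the tautological Azumaya algebra on $X$ and corestrict from closed points. This gives a homomorphism $\mathrm{CH}_0(X)\to H^4(F,\mathbb Z/2)$. Over $F(\sqrt{s_2})$ the algebra is cyclic, so its invariant is zero. Over $F(\sqrt{s_1})$ it is $(\sqrt{s_1},t_1)_2\otimes(s_2,t_2)_2$, and its invariant corestricts to $(s_1)\cup(t_1)\cup(s_2)\cup(t_2)\neq0$.
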